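\documentclass[10pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bZ}{\mathbf{Z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Log}{Log}
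\DeclareMathOperator{\Heis}{Heis}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}

\title{\bf Existence of Anosov diffeomorphisms on arbitrary infra-nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Infra-nilmanifolds are the compact quotients of simply connected nilpotent Lie groups by torsion-free discrete groups of isometries. Conjecturally they are, up to homeomorphism, the only closed manifolds with an Anosov diffeomorphism. Which of them carry one was known for free nilpotent Lie groups and, under restrictions on the lattice or the holonomy, for Lie groups associated to graphs. In this paper we answer the question for all infra-nilmanifolds. The answer is a linear condition on the weights of the derivations commuting with the holonomy, and it can be tested in polynomial time.
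\end{abstract}

\section{Infra-nilmanifolds with an Anosov diffeomorphism}

A diffeomorphism $f$ of a closed manifold is Anosov if the tangent bundle is the sum of two continuous invariant subbundles $E^s$ and $E^u$, exponentially contracted by $f$ and $f^{-1}$ respectively. Smale \cite{smale} asked which manifolds carry such a map. All known examples are homeomorphic to infra-nilmanifolds, and it is conjectured that there are no others. Even within this class the question has remained open, see \cite{guide} and, for nilmanifolds, the recent survey \cite{spatzier}.

\smallskip

We first fix the notation. Let $G$ be a simply connected nilpotent Lie group and $C\subseteq\Aut(G)$ a compact subgroup. If $\Gamma\subseteq G\rtimes C$ is discrete, cocompact and torsion-free, then $M=\Gamma\backslash G$ is an infra-nilmanifold modeled on $G$. The group $N=\Gamma\cap G$ is a lattice in $G$, and the holonomy group $H=\Gamma/N$ is finite. The $\Q$-span of $\log N$ is a rational Lie algebra $\n$, and $N_\Q=\exp(\n)$ is the Mal'cev completion of $N$. The extension
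\[1\to N\to\Gamma\to H\to 1\]
splits once $N$ is replaced by $N_\Q$, so we may assume that $\Gamma\subseteq N_\Q\rtimes H$. This gives the rational holonomy representation, through which we view $H$ as a subgroup of $\Aut(\n)$. We write $V=\n/[\n,\n]$, and a subscript $\R$ or $\C$ denotes extension of scalars.

\smallskip

Porteous \cite{porteous} solved the problem for flat manifolds. Completing the work in \cite{dv09,dv11}, Dekimpe and Der\'e \cite{dd} extended his result to the case where $G$ is free $c$-step nilpotent. There $M$ has an Anosov diffeomorphism exactly when each $\Q$-irreducible summand of the $H$-module $V$, of multiplicity $m$ say, has more than $c/m$ irreducible summands over $\R$. The strongest later results concern the Lie algebras associated to graphs, first studied in this context by Dani and Mainkar \cite{dm05}. Der\'e and Mainkar \cite{derem} allow any holonomy group, but only nilpotency class $2$ and the standard rational form. Der\'e and Witdouck \cite{dw} allow any class and any rational form, but only trivial holonomy.

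\smallskip

We will assume nothing about $G$ or $\Gamma$. Let $\fd$ be the rational Lie algebra of derivations of $\n$ which commute with $H$. Let $V_1,\ldots,V_s$ be the composition factors, over $\Q$, of the $\fd$-module $V$, and let
\[\tau_i:\fd_\R\to\R\]
be the trace on $(V_i)_\R$. We call a subspace of $\fd_\R$ \emph{split} if its elements commute and are diagonalizable over $\R$. Its \emph{weights} are the linear forms by which it acts on its common eigenspaces in $\n_\R$. A Lie algebra grading $\n_\R=\bigoplus_{j\in\Z}\n_j$ by $H$-invariant subspaces defines an element $D\in\fd_\R$, acting as $j$ on $\n_j$. We call the grading \emph{traceless} if $\tau_i(D)=0$ for all $i$. Our main theorem is the following.

\begin{Thm}\label{main}
Let $M$ be any infra-nilmanifold, with $\n$, $H$, $\fd$ and $\tau_1,\ldots,\tau_s$ as above, and let $\fa$ be any maximal split subspace of $\fd_\R$. The following statements are equivalent:
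\begin{center}
$M$ admits an Anosov diffeomorphism.\\
$\Updownarrow$\\
No weight of $\fa$ on $\n_\R$ is a linear combination of $\tau_1|_\fa,\ldots,\tau_s|_\fa$.\\
$\Updownarrow$\\
$\n_\R$ has a traceless $H$-invariant grading with $\n_0=0$.
\end{center}
\end{Thm}

As in the criterion of Porteous, a decomposition over $\Q$ (the $V_i$) is compared with one over $\R$ (the weights). For example, let $\n$ be free $c$-step nilpotent on $r\geq2$ generators and $H=1$. Then $\fa$ consists of the diagonal matrices and the only trace is $\varepsilon_1+\cdots+\varepsilon_r$. This form, or a multiple of it, is a weight exactly when $c\geq r$. The third statement is a counterpart of the characterization of expanding maps by positive gradings \cite{cornulier,dere-grad}. The criterion is also effective in a strong sense.

\begin{Thm}\label{algo}
There is a deterministic polynomial time algorithm which, given the structure constants of $\n$ and matrices generating $H$, decides whether $M$ admits an Anosov diffeomorphism.
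\end{Thm}

An automorphism of $\n$ is \emph{hyperbolic} if it has no eigenvalue of modulus $1$, and \emph{integer-like} if its characteristic polynomial lies in $\Z[X]$ and has constant term $\pm1$. By \cite[Theorem A]{dv09}, $M$ admits an Anosov diffeomorphism if and only if some hyperbolic, integer-like automorphism of $\n$ commutes with every element of $H$. Up to the equivalence of its last two statements (Lemma~\ref{equiv}), Theorem~\ref{main} is therefore a consequence of the next result.

\begin{Thm}\label{alg}
Let $\n$ be a rational nilpotent Lie algebra, $H\subseteq\Aut(\n)$ a finite group and $q\in\N$. There is a hyperbolic, integer-like automorphism commuting with $H$ and having exactly $q$ eigenvalues of modulus less than $1$ if and only if $\n_\R$ has a traceless $H$-invariant grading with $\n_0=0$ and $\sum_{j<0}\dim\n_j=q$.
\end{Thm}

The use of arithmetic groups to produce Anosov automorphisms goes back to Auslander and Scheuneman \cite{as} and Dani \cite{dani}. The relation with tori of automorphisms is also discussed by Cornulier \cite{cornulier}. The facts about algebraic groups that we need are classical. What we add is that the infinitely many rational tori can be replaced by one real split subspace and finitely many traces, for any Lie algebra and any holonomy.

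Section~\ref{nec} shows that the condition is necessary, and Section~\ref{suff} that it is sufficient. In Section~\ref{maxrank} we turn it into a counting condition for the Lie algebras of maximal rank, a class containing all the cases mentioned above. Section~\ref{applic} contains the proof of Theorem~\ref{algo} and further applications. We do not address the conjecture that only infra-nilmanifolds can occur. Neither do we list the Lie groups $G$ which occur: Proposition~\ref{galois} shows that such a list would solve the inverse Galois problem for totally real fields. For algebraic groups we refer to \cite{borel,pr}.

\section{A condition on the weights}\label{nec}

In this section and the next, $\n\neq0$ is a rational nilpotent Lie algebra and $H\subseteq\Aut(\n)$ is finite. Eigenvalues are counted with multiplicity. Let $\bA$ be the Zariski identity component of the centralizer of $H$ in $\Aut(\n_\C)$. It is an algebraic $\Q$-group with Lie algebra $\fd$. Being connected, it preserves every $\fd$-invariant subspace, so it acts on each $V_i$. The determinant on $V_i$ is a $\Q$-character $\chi_i$ of $\bA$ with differential $\tau_i$.

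\begin{Lem}\label{conj}
Let $\mathbf B\subseteq\bA$ be a connected $\R$-subgroup. The maximal split subspaces of its real Lie algebra are the Lie algebras of its maximal $\R$-split tori, and they are conjugate under $\mathbf B(\R)$.
\end{Lem}

\begin{proof}
The Lie algebra of an $\R$-split torus is split. Conversely, if $\fs$ is split, the Zariski closure of $\exp(\fs)$ is a connected subgroup of $\mathbf B$ which is diagonal in a real basis, hence an $\R$-split torus. Finally, the maximal $\R$-split tori are conjugate under $\mathbf B(\R)$ by \cite[15.14]{borel}.
\end{proof}

It is convenient to allow real degrees in a grading.

\begin{Def}
A derivation $D\in\fd_\R$ is called admissible if it is invertible, diagonalizable over $\R$ and satisfies $\tau_i(D)=0$ for all $i$. Its index is the number of its negative eigenvalues.
\end{Def}

\begin{Lem}\label{equiv}
Let $\fa\subseteq\fd_\R$ be a maximal split subspace.
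\begin{enumerate}
\item An admissible derivation exists if and only if no weight of $\fa$ lies in the span of the $\tau_i|_\fa$.
\item An admissible derivation of index $q$ exists if and only if there is a traceless $H$-invariant grading with $\n_0=0$ and $\sum_{j<0}\dim\n_j=q$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Let $\fa_1\subseteq\fa$ be the common kernel of the $\tau_i$. A weight lies in the span of the $\tau_i|_\fa$ exactly when it vanishes on $\fa_1$. There are finitely many weights, so none of them vanishes on $\fa_1$ if and only if $\fa_1$ contains an invertible element. Such an element is admissible. Conversely, Lemma~\ref{conj} conjugates any admissible derivation into $\fa$ by an element of $\bA(\R)$. This does not change the $\tau_i$, so the conjugate lies in $\fa_1$.

(2) A grading as in the statement defines an admissible derivation of index $q$. Conversely, let $D$ be admissible and let $P\subseteq\R$ be the $\Q$-span of its eigenvalues. Approximating a basis of $P$ by rational numbers gives a $\Q$-linear map $\ell:P\to\Q$ which preserves the sign of each eigenvalue. After scaling, $\ell$ maps the eigenvalues into $\Z$. Give degree $\ell(t)$ to the eigenspace of $D$ for $t$. As $\ell$ is additive, this is an $H$-invariant grading, and the trace of its derivation on $V_i$ is $\ell(\tau_i(D))=0$.
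\end{proof}

\begin{Prop}\label{necessary}
Let $\varphi\in\Aut(\n)$ be hyperbolic, integer-like and commute with $H$. If $q$ of its eigenvalues have modulus less than $1$, then there is an admissible derivation of index $q$.
\end{Prop}

\begin{proof}
Replacing $\varphi$ by a positive power, we may assume that $\varphi\in\bA(\Q)$. Let $D$ act as $\log|\lambda|$ on the generalized eigenspace $\n_\C^\lambda$ of $\varphi$. Since $[\n_\C^\lambda,\n_\C^\mu]\subseteq\n_\C^{\lambda\mu}$, the map $D$ is a derivation. It commutes with $H$ and with complex conjugation, so $D\in\fd_\R$. It is diagonalizable over $\R$, invertible and has $q$ negative eigenvalues.

As $D$ is a polynomial in $\varphi$, we have $\tau_i(D)=\log|\chi_i(\varphi)|$. The number $\chi_i(\varphi)$ is rational, and it is a product of eigenvalues of $\varphi$, which are algebraic units. Hence $\chi_i(\varphi)=\pm1$ and $\tau_i(D)=0$.
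\end{proof}

Together with Lemma~\ref{equiv}, this proves one direction of Theorem~\ref{alg}.

\section{Construction of a hyperbolic automorphism}\label{suff}

For the converse we have to turn a real derivation into an automorphism with integer entries. The number field and the unit used in \cite{dd} are replaced by a $\Q$-torus and one of its integral points. We first isolate a reductive subgroup of $\bA$, then choose a torus inside it, and finally apply the unit theorem for tori. Recall that a torus over a field $K$ is \emph{$K$-anisotropic} if it has no nontrivial $K$-character, or equivalently no nontrivial $K$-cocharacter.

\subsection{Reduction to a reductive group}\label{reduction}

By Mostow's theorem \cite{mostow}, a linear algebraic $\Q$-group is the semidirect product of its unipotent radical and a reductive $\Q$-subgroup, which can be chosen to contain any given reductive $\Q$-subgroup. Write $\bA=\bL\ltimes\bU$ in this way. The fixed vectors of $\bU$ in $V_i$ form a nonzero rational submodule. So $\bU$ acts trivially on $V_i$, and $V_i$ is $\Q$-irreducible under $\bL$. Define
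\[\bL_1=\big(\bL\cap\ker\chi_1\cap\cdots\cap\ker\chi_s\big)^0.\]
This group contains the derived group $\bL'$ of $\bL$, which is semisimple. Hence $\bL_1=\bZ\,\bL'$ for a $\Q$-torus $\bZ$ which is central in $\bL$. The Lie algebra of $\bL_1\bU$ is the common kernel of the $\tau_i$.

\begin{Lem}\label{center}
The torus $\bZ$ is $\Q$-anisotropic.
\end{Lem}

\begin{proof}
Let $\gamma$ be a $\Q$-cocharacter of $\bZ$. Its weight spaces in $V_i$ are rational and $\bL$-invariant, so $\gamma(t)$ acts on $V_i$ as a scalar $t^{a_i}$. From $\chi_i(\gamma(t))=1$ we get $a_i=0$. Thus $\gamma(t)$ is unipotent on $V$, and therefore on the nilpotent Lie algebra $\n$. Since $\gamma(t)$ is also semisimple, it is the identity.
\end{proof}

\begin{Lem}\label{intoS}
Let $\bS$ be a maximal $\R$-split torus of $\bL_1$, with real Lie algebra $\fs$. An admissible derivation of index $q$ exists if and only if $\fs$ contains an invertible element with $q$ negative eigenvalues.
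\end{Lem}

\begin{proof}
Every invertible element of $\fs$ is admissible. For the converse, note that the projection $\bL_1\bU\to\bL_1$ is injective on tori, so $\bS$ is also a maximal $\R$-split torus of $\bL_1\bU$. An admissible derivation lies in the Lie algebra of this group, and Lemma~\ref{conj} conjugates it into $\fs$.
\end{proof}

\subsection{Existence of anisotropic tori of full real rank}

The next proposition plays the role of the real minimal splitting fields in \cite{dd}. For semisimple groups it is well known, compare \cite{prag} and \cite[\S7.1]{pr}, and we include the usual approximation argument. It rests on the fact that a semisimple group over $\Q_p$ has a maximal torus which is defined and anisotropic over $\Q_p$ \cite[Theorem 6.21]{pr}.

\begin{Prop}\label{torus}
The group $\bL_1$ has a $\Q$-anisotropic maximal $\Q$-torus $\bT$ which contains a maximal $\R$-split torus of $\bL_1$.
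\end{Prop}

\begin{proof}
If $\bL'$ is trivial, take $\bT=\bZ$. Otherwise fix a prime $p$. Choose a maximal $\R$-torus $\bT_\R$ of $\bL'$ containing a maximal $\R$-split torus, and a $\Q_p$-anisotropic maximal $\Q_p$-torus $\bT_{\Q_p}$ of $\bL'$. For $K=\R$ or $\Q_p$, let $\ft_K\subseteq\fl'_K$ be the Lie algebra of $\bT_K$ and put
\[O_K=\{\Ad(g)Y\mid g\in\bL'(K),\ Y\in\ft_K\text{ regular}\}.\]
For regular $Y$ we have $\fl'_K=\ft_K\oplus[\fl'_K,Y]$. So the map $(g,Y)\mapsto\Ad(g)Y$ is a submersion, and $O_K$ is a nonempty open subset of $\fl'_K$.

Since $\Q$ is dense in $\R\times\Q_p$, there is a rational element $Y\in\fl'$ lying in both $O_\R$ and $O_{\Q_p}$. The identity component $\bT'$ of its centralizer in $\bL'$ is a $\Q$-torus, conjugate to $\bT_K$ over $K$ for both fields $K$. It is anisotropic over $\Q_p$, hence over $\Q$, and it has the same real rank as $\bL'$. Then $\bT=\bZ\,\bT'$ has the same real rank as $\bL_1$, and it is $\Q$-anisotropic by Lemma~\ref{center}.
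\end{proof}

\subsection{Existence of integral points in open cones}

Fix $\bT$ as above. Let $\bS$ be its maximal $\R$-split subtorus and $\fs$ the real Lie algebra of $\bS$. The group $\bT(\R)$ is the direct product of $\exp(\fs)$ and a compact group. Projection onto the first factor gives a continuous surjective homomorphism
\[\Log:\bT(\R)\to\fs,\]
and $\Log(t)$ acts as $\log|\lambda|$ on the eigenspace of $t$ for $\lambda$. Fix a basis of $\n$ and put $\bT(\Z)=\bT\cap\GL_n(\Z)$, where $n=\dim\n$.

\begin{Prop}\label{cone}
Every nonempty open cone in $\fs$ meets $\Log(\bT(\Z))$.
\end{Prop}

\begin{proof}
For a $\Q$-anisotropic torus the quotient $\bT(\R)/\bT(\Z)$ is compact. This is Ono's form of Dirichlet's unit theorem, see \cite[Theorem 4.11]{pr}. Hence all points of $\fs$ lie within a fixed distance of $\Log(\bT(\Z))$. A nonempty open cone contains balls of arbitrarily large radius, so it meets this set.
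\end{proof}

\subsection{Proof of the other direction}

\begin{proof}[Proof of Theorem~\ref{alg}]
One direction was proved in Section~\ref{nec}. Suppose that a grading as in the theorem exists. By Proposition~\ref{torus}, $\bS$ is a maximal $\R$-split torus of $\bL_1$. Lemmas~\ref{equiv} and~\ref{intoS} therefore give an invertible $D\in\fs$ with $q$ negative eigenvalues.

The elements of $\fs$ at which every weight has the same sign as at $D$ form a nonempty open cone. By Proposition~\ref{cone}, it contains $\Log(\varphi)$ for some $\varphi\in\bT(\Z)$. This $\varphi$ is an automorphism of $\n$ commuting with $H$, and it is integer-like since it lies in $\GL_n(\Z)$. The moduli of its eigenvalues are the exponentials of the eigenvalues of $\Log(\varphi)$. So none of them equals $1$ and exactly $q$ are less than $1$.
\end{proof}

As explained in the first section, this also completes the proof of Theorem~\ref{main}.

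\section{Infra-nilmanifolds modeled on Lie groups of maximal rank}\label{maxrank}

A torus of automorphisms of $\n_\C$ acts faithfully on $V_\C$, so its dimension is at most $r=\dim V$. Following \cite{san}, we say that $\n$ has \emph{maximal rank} if this bound is attained. This means that $\n_\C$ has a set $X$ of $r$ generators such that it is graded by the multidegree in $X$. Let $\Delta\subseteq\N^X\setminus\{0\}$ be the set of multidegrees which occur. Since maximal tori are conjugate, $\Delta$ depends only on $\n_\C$, up to renaming the generators. Examples are all rational forms of free nilpotent Lie algebras, of Lie algebras associated to graphs and of nilradicals of Borel subalgebras.

\smallskip

Assume that $\n$ has maximal rank. By Mostow's theorem, $\Aut(\n_\C)$ is the semidirect product of its unipotent radical and a reductive $\Q$-subgroup $\bR$ containing $H$. Write $\fu$ and $\fr$ for their Lie algebras. We identify $V$ with an $\bR$-invariant complement of $[\n,\n]$ in $\n$. The action of $\bR$ on $V$ is faithful, so we regard $\fr$ as a subspace of $\End(V)$. The following lemma is essentially in \cite{dm05}.

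\begin{Lem}\label{blocks}
There is a decomposition $V_\C=\bigoplus_\lambda V_\lambda$ with $\fr_\C=\bigoplus_\lambda\End(V_\lambda)$. Consequently the center $E$ of $\fr$ is a product of number fields, it is normalized by $H$, and $\fr=\End_E(V)$.
\end{Lem}

\begin{proof}
The group $\bR$ contains a torus of dimension $r$, so in some basis $\fr_\C$ contains all diagonal matrices. It is then spanned by matrix units $E_{xy}$. The relation $E_{xy}\in\fr_\C$ is transitive because $\fr_\C$ is a Lie algebra, and symmetric because $\bR$ is reductive. Its equivalence classes span the $V_\lambda$. The algebra $E_\C$ is spanned by the projections onto the $V_\lambda$, and the remaining statements follow.
\end{proof}

Let $E[H]\subseteq\End(V)$ be the algebra generated by $E$ and $H$. Averaging $E$-linear projections over $H$ shows that $V$ and $V_\R$ are semisimple $E[H]$-modules. We decompose $V$ into isotypic components over $\Q$, and each of these into irreducible submodules over $\R$:
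\[V=V^{(1)}\oplus\cdots\oplus V^{(p)},\qquad V^{(i)}_\R=W_{i1}\oplus\cdots\oplus W_{ik_i}.\]
Each $(W_{ij})_\C$ is $E_\C$-invariant, so it has a basis $X_{ij}$ contained in $\bigcup_\lambda V_\lambda$. By Lemma~\ref{blocks}, the diagonal torus for the union of the $X_{ij}$ lies in $\bR$. We can therefore take this union as the generating set $X$. For $e\in\N^X$ write $e(X_{ij})=\sum_{x\in X_{ij}}e(x)$ and $|e|=\sum_{x\in X}e(x)$.

\begin{Def}
A multidegree $e\in\N^X$ is called balanced if, for every $i$, the mean value $e(X_{ij})/|X_{ij}|$ does not depend on $j$.
\end{Def}

\begin{Thm}\label{count}
Let $M$ be an infra-nilmanifold whose Lie algebra $\n$ has maximal rank. The following statements are equivalent:
\begin{center}
$M$ admits an Anosov diffeomorphism.\\
$\Updownarrow$\\
No element of $\Delta$ is balanced.
\end{center}
\end{Thm}

\begin{proof}
Taking $H$-fixed elements gives $\fd=\fr^H\ltimes\fu^H$, where $\fr^H=\End_{E[H]}(V)$. Let $\fa\subseteq\fr^H_\R$ consist of the maps which act on each $W_{ij}$ as a real scalar $\varepsilon_{ij}$. It is split, and the $\varepsilon_{ij}$ form a basis of its dual.

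We check that $\fa$ is maximal. Let $D\in\fd_\R$ be diagonalizable over $\R$ and commute with $\fa$, and let $D'$ be its projection to $\fr^H_\R$. Then $D'$ commutes with $\fa$ and has the same eigenvalues as $D$. So $D'$ preserves $W_{ij}$ and has a real eigenvalue on it. By Schur's lemma it is a scalar there, that is, $D'\in\fa$. Now $D-D'$ is both diagonalizable and nilpotent, hence $D=D'\in\fa$.

The ideal $\fu^H$ acts trivially on the composition factors of $V$. By the double centralizer theorem, each $V^{(i)}$ is a multiple of one irreducible $\fr^H$-module. So the traces in Theorem~\ref{main}, restricted to $\fa$, span the same space as the forms
\[\sum_{j=1}^{k_i}|X_{ij}|\,\varepsilon_{ij}\qquad(1\leq i\leq p).\]
The weights of $\fa$ are the forms $\sum_{i,j}e(X_{ij})\,\varepsilon_{ij}$ with $e\in\Delta$. Such a weight lies in this span exactly when $e$ is balanced.
\end{proof}

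As a first consequence, the criterion of \cite{dd} holds unchanged for the free nilpotent Lie algebras of every variety.

\begin{Cor}
Suppose that $\n$ has nilpotency class $c$ and that $\Aut(\n_\C)\to\GL(V_\C)$ is onto. Then $M$ admits an Anosov diffeomorphism if and only if each $\Q$-irreducible summand of the $H$-module $V$, of multiplicity $m$ say, has more than $c/m$ irreducible summands over $\R$.
\end{Cor}

\begin{proof}
Here $\bR=\GL(V_\C)$ and $E=\Q$, and the stated condition says that $k_i>c$ for all $i$. A nonzero balanced $e$ is nonzero on each of $X_{i1},\ldots,X_{ik_i}$ for some $i$, so $|e|\geq k_i$. If all $k_i$ exceed $c$, it follows that $e\notin\Delta$.

Now let $k=k_i\leq c$ and pick $x_j\in X_{ij}$ for $1\leq j\leq k$. The $W_{ij}$ have a common dimension by \cite[Corollary 2.2]{dd}, so the multidegree $x_1+\cdots+x_k$ is balanced. The $k$-fold bracket is not identically zero on $V_\C^k$. The linearly independent $k$-tuples form a dense $\bR$-orbit, so it is nonzero on each of them. Hence this multidegree lies in $\Delta$.
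\end{proof}

The $c$-step Lie algebra associated to a graph is the free $c$-step nilpotent Lie algebra on the vertices, modulo the brackets of non-adjacent vertices. Suppose that $\n_\C$ is of this form, with $c\geq2$. Then $X$ can be identified with the vertex set, two elements being adjacent when their bracket is nonzero. By \cite[\S3.1]{dw}, $\Delta$ consists of the vertices and of all $e$ with $|e|\leq c$ whose support is connected and has at least two elements. The next corollary removes the restrictions of both \cite{derem} and \cite{dw}.

\begin{Cor}\label{graphs}
Let $\n$ be any rational form of the complex $c$-step Lie algebra associated to a graph, $c\geq2$, and let the holonomy be arbitrary.
\begin{enumerate}
\item $M$ admits an Anosov diffeomorphism if and only if every nonzero balanced $e$ with connected support satisfies $|e|>c$.
\item For $c=2$ this means that $k_i\geq2$ for all $i$, and that $[W_{i1},W_{i2}]=0$ whenever $k_i=2$ and $\dim W_{i1}=\dim W_{i2}$.
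\end{enumerate}
\end{Cor}

\begin{proof}
If a positive multiple of a vertex is balanced, then so is the vertex. With this remark, (1) is Theorem~\ref{count}. A vertex in $X_{ij}$ is balanced exactly when $k_i=1$. If all $k_i\geq2$, the balanced multidegrees with $|e|=2$ are the sums $x+y$ with $x\in X_{i1}$ and $y\in X_{i2}$, where $k_i=2$ and $|X_{i1}|=|X_{i2}|$. This gives (2).
\end{proof}

\section{Some applications of Theorem~\ref{main}}\label{applic}

We return to arbitrary infra-nilmanifolds and begin with the algorithm. By Lemmas~\ref{equiv} and~\ref{intoS}, we have to decide whether a maximal split subspace of $(\fl_1)_\R$ has a zero weight, where $\fl_1$ is the Lie algebra of $\bL_1$. Zero weights of complex Lie algebras were treated algorithmically by Ivanyos and Qiao \cite{iq}. Over $\R$ we avoid computing the split subspace by using Cayley transforms, which we now recall.

Let $\ft$ be a Cartan subalgebra of $(\fl_1)_\R$. Its \emph{split part} consists of its $\R$-diagonalizable elements. A weight of $\ft_\C$ is \emph{imaginary} if it is purely imaginary on $\ft$, or equivalently zero on the split part. An imaginary root $\beta$ with root vector $Y_\beta$ is \emph{noncompact} if the Killing form is positive on $(Y_\beta,\overline{Y_\beta})$, and \emph{compact} otherwise. A noncompact imaginary root $\beta$ defines a Cayley transform. This is an inner automorphism of $(\fl_1)_\C$ carrying $\ft_\C$ to the complexification of a new real Cartan subalgebra. The new split part is spanned by the old one and the image of the coroot of $\beta$. If weights are transported along the transform, the following holds \cite[\S VI.7, Propositions 6.69, 6.70 and 6.72]{knapp}:
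\begin{enumerate}
\item[(a)] the new imaginary weights are the old imaginary weights orthogonal to $\beta$;
\item[(b)] an imaginary root $\alpha$ orthogonal to $\beta$ switches between compact and noncompact exactly when $\alpha+\beta$ is a root;
\item[(c)] the split part of a Cartan subalgebra is a maximal split subspace if and only if there is no noncompact imaginary root.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{algo}]
Linear algebra gives $\fd$ and the unital associative algebra $\mathcal A\subseteq\End(\n)$ which it generates. The radical $J$ of $\mathcal A$ and the primitive central idempotents of $\mathcal A/J$ can be found in polynomial time \cite{fr}. The semisimple modules
\[\bar V=\bigoplus_kJ^kV/J^{k+1}V,\qquad\bar\n=\bigoplus_kJ^k\n/J^{k+1}\n\]
are the sums of the composition factors of $V$ and $\n$. The idempotents cut $\bar V$ into its isotypic components, and the traces on these are positive multiples of the $\tau_i$. So we obtain the common kernel of the $\tau_i$, which is the Lie algebra of $\bL_1\bU$. As $\bU$ acts trivially on $\bar\n$ and $\bL_1$ is reductive, the image of this Lie algebra in $\End(\bar\n)$ is a copy of $\fl_1$ acting on $\n$.

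Next we compute a rational Cartan subalgebra of $\fl_1$ in polynomial time \cite{gir}, say with basis $t_1,\ldots,t_l$. If $l=0$, the answer is negative. Otherwise let $\Omega$ be its set of weights on $\n_\C\oplus(\fl_1)_\C$, which has at most $w=n+n^2$ elements. Two distinct weights agree on $t(k)=\sum_ik^{i-1}t_i$ for fewer than $l$ values of $k$. So some $t=t(k)$ with $1\leq k\leq lw^2$ separates all weights, and we find one by maximizing the number of distinct eigenvalues. The weight spaces are then the eigenspaces of $t$. In particular, each weight and its weight space are defined over the field generated by one eigenvalue of $t$.

We now record which weights are imaginary, which imaginary roots $\beta$ are noncompact, which weights are orthogonal to $\beta$ (that is, vanish on $[Y_\beta,\overline{Y_\beta}]$), and which sums of two roots are roots. There are polynomially many such questions. Each involves at most four eigenvalues of $t$, so it is a computation in a number field of degree at most $w^4$. Factorization, linear algebra and sign determination in such fields take polynomial time \cite{lenstra,bpr}.

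The rest uses only this table. Start with the list of imaginary elements of $\Omega$. As long as it contains a noncompact root $\beta$, delete the weights not orthogonal to $\beta$ and update the types of the remaining roots by (b). Each round deletes $\beta$, so there are at most $w$ rounds. By (a) and (c), the final list consists of the weights which vanish on a maximal split subspace. Hence $M$ admits an Anosov diffeomorphism if and only if this list contains no weight of $\n_\C$.
\end{proof}

Theorem~\ref{alg} also determines the possible dimensions of the stable bundle. The passage between $M$ and $\n$ is that of \cite{dv09}, and we only have to keep track of $q$.

\begin{Prop}
An infra-nilmanifold has an Anosov diffeomorphism with $\dim E^s=q$ if and only if $\n_\R$ has a traceless $H$-invariant grading with $\n_0=0$ and $\sum_{j<0}\dim\n_j=q$.
\end{Prop}

\begin{proof}
An Anosov diffeomorphism with $\dim E^s=q$ induces an automorphism $\theta$ of $\Gamma$. Since $N$ is characteristic, the diffeomorphism lifts to $N\backslash G$. By Manning's theorem \cite{manning} the lift is topologically conjugate to a hyperbolic automorphism, so $\theta|_N$ is hyperbolic with $q$ eigenvalues of modulus less than $1$. Extend $\theta$ to $N_\Q\rtimes H$. All complements of $N_\Q$ in this group are conjugate. After composing $\theta$ with conjugation by an element of $N_\Q$, which does not change its characteristic polynomial on $\n$, we thus have $\theta(H)=H$. A power of $\theta$ commutes with $H$, and Theorem~\ref{alg} gives the grading.

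Conversely, let $\varphi$ be the automorphism given by Theorem~\ref{alg}. The translation parts of the elements of $\Gamma\subseteq N_\Q\rtimes H$ generate a lattice $N'$ containing $N$ with finite index. An integer-like automorphism has a power preserving any given lattice in $N_\Q$ \cite{dek01}. So some positive power of $\varphi$ preserves $N$, $N'$ and every coset $Nx\subseteq N'$. As it commutes with $H$, this power normalizes $\Gamma$. It induces an Anosov diffeomorphism with $\dim E^s=q$.
\end{proof}

The traces $\tau_i$ are the only place where the rational structure enters Theorem~\ref{main}. The next example shows that they cannot be replaced by information at the completions of $\Q$. This contrasts with expanding maps, whose existence depends only on $\n_\C$ \cite{cornulier,dere-grad}.

\begin{Prop}
There are two nilmanifolds modeled on the same Lie group, whose fundamental groups have isomorphic profinite completions, such that exactly one of them admits an Anosov diffeomorphism.
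\end{Prop}

\begin{proof}
We use the classical pair of locally isomorphic algebras
\[E_1=\Q(\sqrt{13})\times\Q(\sqrt{17})\times\Q(\sqrt{221}),\qquad E_2=\Q(\sqrt{13},\sqrt{17})\times\Q\times\Q.\]
For every prime $p$, one of $13$, $17$, $221$ is a square in $\Q_p$. If $b$ is another of the three and $B=\Q_p[x]/(x^2-b)$, then both $E_i\otimes\Q_p$ are isomorphic to $B^2\times\Q_p^2$. So the maximal orders $\mathcal O_i\subseteq E_i$ have isomorphic profinite completions $\widehat{\mathcal O}_i$. Let $\Heis$ denote the group of upper unitriangular $3\times3$ matrices. The groups $\Heis(\mathcal O_i)$ are lattices in $\Heis(\R)^6$, and their profinite completions $\Heis(\widehat{\mathcal O}_i)$ are isomorphic.

The corresponding graph consists of six disjoint edges. We have $V=E_i^2$, and we can choose $\bR$ to contain $\GL_2(E_i)$. Then each $V_\lambda$ is spanned by a union of edges. It is a single edge, because a transposition of two generators in the same $V_\lambda$ preserves $\Delta$. So $E=E_i$. For $E_1$ every isotypic component splits into four real lines. For $E_2$ a factor $\Q$ gives a component which splits into two lines that do not commute. The result now follows from Corollary~\ref{graphs}(2).
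\end{proof}

Finally, one can ask which Lie groups $G$ occur, as Lauret and Will do in low dimensions \cite{lw}. We show that this question contains an open problem of number theory. The rational forms below are obtained by Galois descent, as in \cite{dere-new,dw}.

\begin{Prop}\label{galois}
For every finite group $F$ with $|F|\geq3$ one can construct a simply connected nilpotent Lie group $G_F$ with the following property. Some infra-nilmanifold modeled on $G_F$ admits an Anosov diffeomorphism if and only if $F$ is the Galois group of a totally real Galois extension of $\Q$.
\end{Prop}

\begin{proof}
Let $X$ be the disjoint union of $F$ and the coset spaces $F/K$, where $K$ runs through the maximal subgroups of $F$. Choose pairwise distinct integers $a_g\geq2$ for $g\in F\setminus\{1\}$ and $a_K\geq2$ for these $K$. Let $\Delta\subseteq\N^X$ consist of the elements of $X$ and the formal sums
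\[k\cdot g+h\quad(g\neq h\in F,\ 1\leq k\leq a_{g^{-1}h}),\qquad k\cdot g+gK\quad(g\in F,\ 1\leq k\leq a_K).\]
All these multidegrees occur in the free Lie algebra on $X$. Removing one generator from such a sum gives an element of $\Delta$ or a multidegree $k\cdot g$ with $k\geq2$, and the latter does not occur. So the homogeneous parts with multidegree outside $\Delta$ span an ideal. The quotient is a rational nilpotent Lie algebra $\fm$ of maximal rank with set of multidegrees $\Delta$. Let $G_F$ be the Lie group of $\fm_\R$.

Left multiplication by $F$ preserves $\Delta$. Conversely, a permutation $\pi$ of $X$ preserving $\Delta$ preserves $F$, which is the set of those $x$ with $2x+y\in\Delta$ for some $y$. Since the numbers $a_g$ and $a_K$ are distinct, $\pi(gh)=\pi(g)h$ and $\pi(gK)=\pi(g)K$. So the symmetry group of $\Delta$ is $F$, and it contains no transposition.

An Anosov diffeomorphism lifts to the covering nilmanifold, so we may take $H=1$. Let $\n$ be a rational form of $\fm_\R$. As there are no transpositions, all $V_\lambda$ are lines and $\bR^0$ is a torus. This torus is $\R$-split, because $\Aut(\fm_\R)$ contains a split torus of the same dimension. The absolute Galois group permutes the lines $V_\lambda$ and preserves $\Delta$. It thus acts on $X$ through a subgroup $F'\subseteq F$, which is the Galois group of a totally real field. The $V^{(i)}$ correspond to the $F'$-orbits and the $X_{ij}$ are single points, so balanced means $F'$-invariant.

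If $F'\neq F$, then $F'$ fixes a point of some $F/K$, and this point is a balanced element of $\Delta$. If $F'=F$, no element of $\Delta$ is invariant: there are no fixed points in $X$, and every other support has two elements and meets the orbit $F$ of size at least $3$. By Theorem~\ref{count}, an Anosov diffeomorphism exists exactly when $F'=F$.

It remains to realize $F'=F$ when $F\cong\Gal(L/\Q)$ with $L\subseteq\R$. For this, take as $\n$ the fixed points of the diagonal action of $F$ on $L\otimes_\Q\fm$. This is a rational form of $\fm_\R$, and the Galois group acts on $X$ through all of $F$.
\end{proof}

\end{document}
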